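# On the unramified Fontaine–Mazur conjecture for infinite class field towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct number fields whose Hilbert $p$-class field tower is infinite and satisfies the unramified Fontaine–Mazur conjecture: its Galois group has no infinite $p$-adic analytic quotient. We also prove Boston's strengthening of the conjecture for these towers, in all dimensions and for all coefficient rings.

## 1. Introduction

Let $p$ be any prime and let $K$ be a number field. Write $K^{\mathrm{ur}}$ for the maximal pro-$p$ extension of $K$ unramified at all places, and put $\Gamma_K=\mathrm{Gal}(K^{\mathrm{ur}}/K)$. Golod and Shafarevich [GS] showed that $\Gamma_K$ can be infinite. Fontaine and Mazur [FM, Conjecture 5b] conjectured that it never has an infinite $p$-adic analytic quotient. Boston's conjecture [Bo2, Conjecture 2] predicts more: every continuous homomorphism $\Gamma_K\to\mathrm{GL}_N(A)$ has finite image when $A$ is a *coefficient ring*, that is, a complete Noetherian local ring with finite residue field of characteristic $p$.

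Both statements are trivial if $\Gamma_K$ is finite. To our knowledge, neither has been verified for any field with $\Gamma_K$ infinite. Our main result provides such fields.

**Theorem 1.1** (Theorem 6.4). *There is a constant $n_0$, independent of $p$, with the following property. Let $F$ be a number field of degree at least $n_0$ and class number prime to $p$. Then $F$ has infinitely many cyclic extensions $K$ of degree $p$ such that*

1. *$\Gamma_K$ is infinite;*
2. *for every $N$ and every coefficient ring $A$, every continuous homomorphism $\Gamma_K\to \mathrm{GL}_N(A)$ has finite image.*

The layers of the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$ have class number prime to $p$ [Wa, Theorem 10.4]. We therefore obtain:

**Corollary 1.2.** *For every prime $p$ there are infinitely many number fields, all of the same degree, whose $p$-class field tower is infinite and satisfies the conjectures of Fontaine–Mazur and Boston.*

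Part (2) of Theorem 1.1 comes from a growth property which does not refer to representations.

**Theorem 1.3** (Theorems 4.2 and 6.4). *The fields $K$ in Theorem 1.1 can be chosen so that, for every infinite quotient $H$ of $\mathrm{Gal}(K^{\mathrm{ur}}/F)$, the minimal number of generators of the $n$-th lower central factor of $H$ tends to infinity with $n$.*

Earlier evidence for the conjectures is of two kinds. Automorphic methods treat many odd two-dimensional representations over totally real fields, and give finiteness theorems for unramified deformation rings; see [BT], [AC]. The group-theoretic approach begins with Boston [Bo1], [Bo2] and is continued in [Wi], [La], [HM], [Ma], [Lu1]; see also the recent papers [Fe], [Lu2]. It excludes analytic quotients of a restricted shape, such as uniform or powerful ones, or representations of small dimension. For example, Maire [Ma] finds imaginary quadratic fields with infinite $2$-tower for which $\Gamma_K$ has no non-trivial uniform quotient. As he points out, the conjecture for $K$ requires this statement at every finite level above $K$. Theorem 1.1 covers all levels of the $p$-tower at once.

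**Remark 1.4.** The conjectures remain open for general $K$. Our results concern the pro-$p$ tower, and say nothing about unramified representations whose image is not a pro-$p$ group. The constant $n_0$ is effective but very large.

### 1.1. Finiteness of linear quotients

Let $K/F$ be cyclic of degree $p$ and tamely ramified, and let $G=\mathrm{Gal}(K^{\mathrm{ur}}/F)$. Each ramified prime gives a pair of commuting elements of $G$: a generator of inertia and a Frobenius element. If $F$ has many units, class field theory lets us prescribe many of these pairs modulo the Frattini subgroup. This imposes quadratic relations on the graded Lie algebra of every quotient of $G$.

We choose these to be Steinberg relations over a finitely presented, infinite-dimensional graded algebra $B$ in which every monomial is nilpotent. Such an algebra has no infinite-dimensional graded quotient with bounded Hilbert function. We transfer this property to the Lie algebra and then to $G$.

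The algebra $B$ is built from an infinite finitely presented nil semigroup. The first such semigroup is due to Ivanov-Pogodaev and Kanel-Belov [IK], and a finitely presented nil algebra is constructed in [Op]. We need a presentation of a particular form, so we give a complete construction in the appendix.

### 1.2. Infinitude

The group $G$ is given by far too many relations for the Golod–Shafarevich inequality to apply, and we know only their leading terms. We instead map the generators of $G$ to $15\times15$ matrices over the completion of $B$, so that almost all relations hold up to terms of degree three. We then divide $B$ by the errors.

To leave room for this, we take $B$ to be the Segre product of the semigroup algebra with a free algebra on $d$ generators. There are only $O(d^2)$ errors, and the free factor absorbs them while remaining infinite-dimensional.

### 1.3. Overview by section

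Section 2 introduces $B$. In Section 3 we define the commuting pairs and study the Lie algebras in which they commute. In Section 4 we deduce the finiteness of linear quotients, and in Section 5 we prove the criterion for infinitude. The fields $K$ are constructed in Section 6. Appendix A contains the construction of the nil semigroup.

### 1.4. Notation

Subgroups of profinite groups are closed and homomorphisms are continuous. For a pro-$p$ group $G$ we write $\Phi(G)$ for its Frattini subgroup and $\gamma_n=\gamma_n(G)$ for its lower central series. We put
$$\mathfrak h(G)=\bigoplus_{n\ge1}(\gamma_n/\gamma_{n+1})\otimes\mathbb F_p.$$
This is a graded Lie algebra over $\mathbb F_p$, generated by $\mathfrak h(G)_1=G/\Phi(G)$. The length of a word $w$ is $|w|$, and a *factor* of $w$ is a block of consecutive letters.

## 2. A graded algebra with nilpotent monomials

A *rewriting system* $(\Sigma,f,Z)$ consists of a finite alphabet $\Sigma$, an involution $f$ of the set $\Sigma^2$ of two-letter words, and a subset $Z\subset\Sigma^2$. A *move* replaces a two-letter factor $u$ of a word by $f(u)$. Two words are *equivalent* if they are related by moves. A word is *null* if it is equivalent to a word with a factor in $Z$. In particular, a word with a null factor is null.

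The *algebra* of the system is the quotient of $\mathbb F_p\langle\Sigma\rangle$ by the elements $u-f(u)$ and the elements of $Z$. It is graded, and the classes of non-null words form a basis.

**Theorem 2.1** (Propositions A.3 and A.4). *There is a rewriting system in which every non-empty word has a null power, and in which there are non-null words of every length.*

Fix such a system, independently of $p$. Let $s=|\Sigma|$ and let $R$ be its algebra. Then $1\le\dim R_n\le s^n$ for all $n$.

Let $d\ge1$ and $X=\Sigma\times\{1,\dots,d\}$. We make $X$ into a rewriting system by letting $f$ act on the $\Sigma$-components, leaving the second components in place, and by taking the preimage of $Z$. We keep the names $f$ and $Z$. Every non-empty word in $X$ has a null power. The algebra of this system is
$$B=\bigoplus_{n\ge0}R_n\otimes T_n,\qquad T=\mathbb F_p\langle y_1,\dots,y_d\rangle .$$

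The next lemma is a form of the periodicity argument of Morse and Hedlund [MH].

**Lemma 2.2.** *For every integer $C\ge1$ there is an integer $n(C)$ with the following property. If $\overline B$ is a graded quotient of $B$, $n\ge n(C)$ and $\dim\overline B_n\le C$, then $\overline B_{n+C}=0$.*

*Proof.* Choose $e$ such that $w^e$ is null whenever $1\le|w|\le C$, and put $n(C)=eC$. Order the words of each length lexicographically. Call a word *reduced* if its image in $\overline B$ is not a linear combination of the images of smaller words of the same length. The reduced words form a basis of $\overline B$. They are non-null, and their factors are reduced.

Suppose that there is a reduced word of length $n+C$. It has factors of length $n$ in $C+1$ positions, so two of these factors are equal. If their positions differ by $j$, then $1\le j\le C$ and the factor has period $j$. It therefore begins with $w^e$ for a word $w$ of length $j$, so it is null. This is a contradiction. ∎

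## 3. Steinberg relations

Our matrix indices run over $\mathbb Z/3\times\{1,\dots,5\}$. The first component of an index $i$ is its *level*, $\mathrm{lev}(i)$. A pair $(i,j)$ is *$n$-admissible* if $i\ne j$ and $\mathrm{lev}(j)-\mathrm{lev}(i)=n$ in $\mathbb Z/3$. There are at most $75$ such pairs. Whenever we write $x_{ij}(w)$, it is understood that $w$ is a non-empty word in $X$ and that $(i,j)$ is $|w|$-admissible.

Let $V$ be the $\mathbb F_p$-vector space with basis consisting of a symbol $z$ and the symbols $x_{ij}(a)$ for $a\in X$. Its dimension is
$$D=75sd+1.$$
Let $\mathcal P\subset V\times V$ be the set of the following pairs, where $a,b,a',b'\in X$:

- **(P0)** $\big(z,\ x_{ij}(a)\big)$;
- **(P1)** $\big(z+x_{ij}(a),\ x_{kl}(b)\big)$, with $j\ne k$ and $i\ne l$;
- **(P2)** $\big(z+x_{ij}(a)+x_{ik}(a'),\ x_{jl}(b)-x_{kl}(b')\big)$, with $j\neq k$ and $a'b'\in\{ab,f(ab)\}$;
- **(P3)** $\big(z+x_{ij}(a),\ x_{jl}(b)\big)$, with $ab\in Z$.

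There are at most $D$ pairs of type (P0), at most $D^2$ of types (P1) and (P3) together, and at most $8D^2$ of type (P2). Hence $|\mathcal P|\le10D^2$.

Define a linear map $\theta:V\to M_{15}(B_1)$ by $\theta(z)=0$ and $\theta(x_{ij}(a))=aE_{ij}$, where the $E_{ij}$ are the matrix units.

**Lemma 3.1.** *If $(\xi,\eta)\in\mathcal P$, then $\theta(\xi)^2=\theta(\xi)\theta(\eta)=\theta(\eta)\theta(\xi)=0$.*

*Proof.* For (P0) we have $\theta(\xi)=0$. In the other cases $\theta(\xi)$ is supported in row $i$, while column $i$ vanishes in both $\theta(\xi)$ and $\theta(\eta)$. Here $l\neq i$ in (P2) and (P3) because the levels differ. So the first and third products vanish. The second product is $0$, $(ab-a'b')E_{il}$ or $abE_{il}$, respectively, and these are zero over $B$. ∎

A *$\mathcal P$-algebra* is a graded Lie algebra $\mathfrak h=\bigoplus_{n\geq1}\mathfrak h_n$ over $\mathbb F_p$, generated by $\mathfrak h_1$, with a surjection $V\to\mathfrak h_1$ under which every pair in $\mathcal P$ commutes. For the rest of this section $\mathfrak h$ is a $\mathcal P$-algebra. By (P0) the element $z$ is central, so it may be omitted from (P1)–(P3).

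The following lemma is a Lie algebra analogue of the finite presentation of Steinberg groups due to Krstić and McCool [KM].

**Lemma 3.2.** *There are elements $x_{ij}(w)\in\mathfrak h_{|w|}$, equal to the given ones when $|w|=1$, such that*
$$[x_{ij}(v),x_{kl}(w)]=0\qquad(j\ne k,\ i\ne l),\tag{3.1}$$
$$[x_{ij}(v),x_{jl}(w)]=x_{il}(vw)\qquad(i\ne l).\tag{3.2}$$
*Moreover, $x_{il}(u)=x_{il}(f(u))$ for $u\in X^2$, and $x_{il}(u)=0$ for $u\in Z$.*

*Proof.* By induction on $n$ we define the elements for words of length $n$ and prove the relations for $|v|+|w|=n$.

For $n=2$, relation (3.1) is (P1). Expanding (P2) and using (P1) gives
$$[x_{ij}(a),x_{jl}(b)]=[x_{ik}(a'),x_{kl}(b')].$$
Taking $a'b'=ab$ shows that the left side is independent of $j$, and we define $x_{il}(ab)$ to be its value. Taking $a'b'=f(ab)$, and using (P3), gives the last assertion of the lemma.

Let $n\ge3$. To prove (3.1) we may assume by symmetry that $v=v'v''$ with both parts non-empty. Choose $r\notin\{i,j,k,l\}$ of level $\mathrm{lev}(i)+|v'|$. By induction $x_{ij}(v)=[x_{ir}(v'),x_{rj}(v'')]$, and $x_{kl}(w)$ commutes with both entries of this bracket.

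To prove (3.2), fix a word $w$ of length $n$ and an $n$-admissible pair $(i,l)$. For $0<m<n$ and $j\notin\{i,l\}$ of level $\mathrm{lev}(i)+m$, put
$$y(m,j)=[x_{ij}(w_{\le m}),x_{jl}(w_{>m})].$$
We must show that these elements are all equal; their common value then defines $x_{il}(w)$. Suppose that $m<m'$ and $j\ne k$. Write $w=w_1w_2w_3$, cutting after the $m$-th and $m'$-th letters. Since $x_{ij}(w_1)$ commutes with $x_{kl}(w_3)$, we have
$$y(m,j)=[x_{ij}(w_1),[x_{jk}(w_2),x_{kl}(w_3)]]=[[x_{ij}(w_1),x_{jk}(w_2)],x_{kl}(w_3)]=y(m',k).$$
There are at least two choices of $m$, and at least three choices of $j$ for each. Thus $y(m,j)$ and $y(m,j')$ both equal $y(m',k)$ for any $m'\neq m$ and a suitable $k\notin\{j,j'\}$. All the elements are therefore equal. ∎

**Lemma 3.3.** *For $n\ge1$ the space $\mathfrak h_{n+1}$ is spanned by the brackets $[x_{ij}(a),x_{kl}(w)]$ with $|a|=1$ and $|w|=n$.*

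*Proof.* Put $h_{ij}(v,w)=[x_{ij}(v),x_{ji}(w)]$. Here $|v|+|w|$ is divisible by $3$. If $v=v'v''$ with both parts non-empty, and $r\notin\{i,j\}$ has level $\mathrm{lev}(i)+|v'|$, then (3.2) and the Jacobi identity give
$$h_{ij}(v'v'',w)=h_{ir}(v',v''w)+h_{rj}(v'',wv').\tag{3.3}$$

Let $\mathfrak h'$ be the span of all the elements $x_{ij}(w)$ and $h_{ij}(v,w)$. The bracket of any two $x$'s lies in $\mathfrak h'$. We claim that $[x_{kl}(a),h_{ij}(v,w)]\in\mathfrak h'$ as well.

If $\{k,l\}\ne\{i,j\}$, then the bracket of $x_{kl}(a)$ with $x_{ij}(v)$ or with $x_{ji}(w)$ is either zero or an $x$ up to sign. The claim then follows from the Jacobi identity. If $\{k,l\}=\{i,j\}$, we may assume that $|v|\ge2$, since $h_{ij}(v,w)=-h_{ji}(w,v)$. Then (3.3) reduces us to the first case.

Hence $\mathfrak h=\mathbb F_pz+\mathfrak h'$. By (3.3), each $h_{ij}(v,w)$ is a sum of elements of the same kind whose first argument is a letter. Together with (3.2), this proves the lemma. ∎

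**Proposition 3.4.** *Let $C\geq 1$. If $\dim\mathfrak h_n\le C$ for some $n\ge n(75C)$, then $\mathfrak h_{n+75C+1}=0$.*

*Proof.* Extend each $x_{ij}$ linearly. For $m\geq1$ let $I_m\subset\mathbb F_p\langle X\rangle_m$ be the intersection of the kernels of the maps $x_{ij}$, over all $m$-admissible pairs. By (3.2), $I=\bigoplus I_m$ is a two-sided ideal. By the last assertion of Lemma 3.2 it contains the relations of $B$.

Thus $\overline B=\mathbb F_p\langle X\rangle/I$ is a graded quotient of $B$ with $\dim\overline B_n\le75C$. Lemma 2.2 shows that $x_{kl}(w)=0$ whenever $|w|=n+75C$. Now apply Lemma 3.3. ∎

## 4. Finiteness of linear quotients

**Definition 4.1.** A *$\mathcal P$-group* is a pro-$p$ group $G$ with finite abelianization, together with a surjection $V\to G/\Phi(G)$ such that the image of every pair in $\mathcal P$ lifts to a commuting pair in $G$.

Quotients of $\mathcal P$-groups are $\mathcal P$-groups. If $G$ is a $\mathcal P$-group, then $\mathfrak h(G)$ is a $\mathcal P$-algebra. Moreover, each $\gamma_n(G)$ is open, because $\gamma_n/\gamma_{n+1}$ is a quotient of the $n$-th tensor power of $G^{\mathrm{ab}}$.

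**Theorem 4.2.** *If $G$ is an infinite $\mathcal P$-group, then $\dim\mathfrak h(G)_n\to\infty$. In particular, a $\mathcal P$-group which is $p$-adic analytic or virtually solvable is finite.*

*Proof.* If the dimensions do not tend to infinity, then $\mathfrak h(G)_n=0$ for some $n$ by Proposition 3.4. Hence $\gamma_n=\gamma_{n+1}$, so $\gamma_n=1$ and $G$ is finite.

A $p$-adic analytic pro-$p$ group has a uniform bound on the number of generators of its subgroups, so it is finite if it is a $\mathcal P$-group. If $U$ is an open normal subgroup of a $\mathcal P$-group $G$, then $G/[U,U]$ is $p$-adic analytic, so $[U,U]$ is open. Iterating this proves the virtually solvable case. ∎

This suffices for the conjecture of Fontaine and Mazur. For Boston's conjecture we also need coefficients of characteristic $p$.

**Proposition 4.3.** *Let $G$ be a $\mathcal P$-group and let $E$ be a non-archimedean local field of residue characteristic $p$. Then every homomorphism $\rho:G\to\mathrm{GL}_N(E)$ has finite image.*

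*Proof.* Suppose that $H=\rho(G)$ is infinite, and let $\mathbf H$ be its Zariski closure over $\overline E$. By Theorem 4.2, $\mathbf H^0$ is not solvable. Divide $\mathbf H$ by its radical and then by the scheme-theoretic centre of the identity component, embed the result in a general linear group, and enlarge $E$. In this way we may assume that $\mathbf H$ is defined over $E$ and that $\mathbf H^0$ is non-trivial, semisimple and adjoint. Then $H$ is still infinite, and
$$(\mathrm{Lie}\,\mathbf H)^H\subset\mathrm{Lie}\,Z(\mathbf H^0)=0.\tag{4.1}$$

Let $\mathcal O$ be the ring of integers of $E$, let $\varpi$ be a uniformizer, and let $M=M_N(\mathcal O)$. After conjugation $H\subset\mathrm{GL}_N(\mathcal O)$, and $H$ acts on $M$ by conjugation. Let $J$ be the augmentation ideal of $\mathcal O[H]$. Put $C=N^2\dim_{\mathbb F_p}(\mathcal O/\varpi)$ and $L=75C+1$.

The groups $\gamma_n=\gamma_n(H)$ are non-trivial and have trivial intersection. So there is a largest integer $\delta_n$ with $\gamma_n\subset1+\varpi^{\delta_n}M$, and $\delta_n\to\infty$. Fix $n\ge n(75C)$ with $\delta_n>0$. The map
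$$\lambda:\gamma_n\to M/\varpi^{\delta_n}M,\qquad g\mapsto\varpi^{-\delta_n}(g-1),$$
is an $H$-equivariant homomorphism. For $j\ge n$ let $\Lambda_j$ be the $\mathcal O$-span of $\lambda(\gamma_j)$. Since
$$\lambda(hgh^{-1}g^{-1})=(h-1)\cdot\lambda(g),\tag{4.2}$$
we have $\Lambda_{j+1}=J\Lambda_j$.

Let $\mathfrak k_j$ be the kernel of the induced map $\mathfrak h(H)_j\to\Lambda_j/(\varpi,J)\Lambda_j$. By (4.2), $\mathfrak k=\bigoplus_{j\ge n}\mathfrak k_j$ is stable under brackets with $\mathfrak h(H)_1$, so it is an ideal. The $\mathcal O$-module $\Lambda_n$ needs at most $N^2$ generators. Thus the $\mathcal P$-algebra $\mathfrak h(H)/\mathfrak k$ has dimension at most $C$ in degree $n$.

By Proposition 3.4 this algebra vanishes in degree $n+L$, which means that $\Lambda_{n+L}=(\varpi,J)\Lambda_{n+L}$. As $H$ is a pro-$p$ group, the ideal $(\varpi,J)$ acts nilpotently on this finite module. Hence $J^L\Lambda_n=\Lambda_{n+L}=0$.

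Now let $n$ vary. Choose $1+\varpi^{\delta_n}Y_n\in\gamma_n$ with $Y_n\in M\setminus\varpi M$, and let $Y\neq0$ be a limit point of the $Y_n$. We have shown that $J^LY_n\subset\varpi^{\delta_n}M$, so $J^LY=0$. If a polynomial $\phi$ vanishes on $\mathbf H$, then
$$0=\varpi^{-\delta_n}\phi(1+\varpi^{\delta_n}Y_n)=d\phi_1(Y_n)+O(\varpi^{\delta_n}).$$
Hence $Y\in\mathrm{Lie}\,\mathbf H$. The last non-zero module in the sequence $J^rY$, $r\geq 0$, consists of $H$-invariant vectors. This contradicts (4.1). ∎

The passage from local fields to coefficient rings is known; see [Lu1]. We include the short argument.

**Theorem 4.4.** *Let $G$ be a $\mathcal P$-group and $A$ a coefficient ring. Then every homomorphism $\rho:G\to\mathrm{GL}_N(A)$ has finite image.*

*Proof.* First let $A$ be a domain, and use induction on its dimension. If $\dim A\le1$, then $A$ is finite or is a closed subring of a local field, and Proposition 4.3 applies.

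Let $\dim A\ge2$, and suppose that the image is infinite. Choose a countable basis $(U_i)$ of open subgroups of $G$. For each $i$ choose a non-zero entry $a_i$ of a matrix $\rho(g)-1$ with $g\in U_i$. Only countably many primes of height one contain some $a_i$. These primes, and the zero ideal, are closed subgroups of infinite index in the maximal ideal $\mathfrak m$. By Baire's theorem some $a\in\mathfrak m$ lies in none of them. A prime $\mathfrak p$ minimal over $a$ has height one, so it contains no $a_i$. Then $\rho\bmod\mathfrak p$ has infinite image, contrary to the induction hypothesis.

For general $A$, it follows that some open subgroup of $G$ acts trivially modulo every minimal prime. Its image lies in $1+M_N(\sqrt0)$, which is a nilpotent group. So $\rho(G)$ is finite by Theorem 4.2. ∎

## 5. A criterion for infinitude

We use the Golod–Shafarevich theorem in the following form ([GS]; see [Er, §2]). Let $I\subset T$ be an ideal generated by homogeneous elements of degree at least $2$, with at most $r_n$ of degree $n$. If
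$$1-dt+\sum_{n\ge2}r_nt^n<0\quad\text{for some }0<t<1,\tag{5.1}$$
then $T/I$ is infinite-dimensional. As in Golod's construction of nil algebras [Go], we apply it after imposing all homogeneous components of a relation separately.

Let $\mathcal F$ be a free pro-$p$ group with $\mathcal F/\Phi(\mathcal F)=V$, and write $\bar g\in V$ for the image of $g\in\mathcal F$.

**Proposition 5.1.** *There is an integer $d_0$, depending only on $s$, such that the following holds for $d\ge d_0$. Let $(\tau_v,\sigma_v)_{v\in S}$ be a family of at most $50D^2$ pairs in $\mathcal F$. Assume that $(\bar\tau_v,\bar\sigma_v)\in\mathcal P$ for all but at most $D$ of them. Then the quotient $G$ of $\mathcal F$ by the relations $\tau_v^p=[\tau_v,\sigma_v]=1$, $v\in S$, is infinite.*

*Proof.* Let $\widehat B_+=\prod_{n\ge1}B_n$. The group $1+M_{15}(\widehat B_+)$ is a pro-$p$ group. Define a homomorphism $\Theta$ from $\mathcal F$ to this group by sending each element $g$ of a free basis to $1+\theta(\bar g)$. Then, for every $g\in\mathcal F$, the degree one part of $\Theta(g)$ is $\theta(\bar g)$.

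Write $\Theta(\tau_v)=1+\alpha_v$ and $\Theta(\sigma_v)=1+\beta_v$. The relations of $G$ hold over any quotient ring in which the matrices
$$\alpha_v^p,\qquad\alpha_v\beta_v-\beta_v\alpha_v\tag{5.2}$$
vanish. These matrices have no terms of degree less than $2$. By Lemma 3.1 they have no terms of degree $2$ when $(\bar\tau_v,\bar\sigma_v)\in\mathcal P$.

For each $v$ the two matrices (5.2) have $450$ entries. The degree $n$ part of an entry lies in $R_n\otimes T_n$. Expanding it in a basis of $R_n$ gives at most $s^n$ coefficients in $T_n$. Let $I\subset T$ be the ideal generated by all these coefficients. We may take
$$r_2=450\,Ds^2,\qquad r_n=22500\,D^2s^n\quad(n\ge3).$$
Let $d\ge4s$ and $t=2/d$. Since $D\le76sd$, we obtain
$$\sum_{n\ge2}r_nt^n\le450\,D(2s/d)^2+45000\,D^2(2s/d)^3=O(s^5/d),$$
with an absolute implied constant. As $1-dt=-1$, inequality (5.1) holds once $d$ is large in terms of $s$.

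Then $T/I$ is non-zero in every degree. So is the quotient $\overline B=\bigoplus R_n\otimes(T/I)_n$ of $B$. By construction, $\Theta$ induces a representation $\overline\Theta$ of $G$ over the completion of $\overline B$.

Suppose that $G$ is finite. Then the $n$-th power of the augmentation ideal of $\mathbb F_p[G]$ vanishes for some $n\geq 1$. Choose a word $a_1\cdots a_n$ with non-zero image in $\overline B$. Choose indices $i_0,\dots,i_n$ of consecutive levels, and elements $g_r\in\mathcal F$ with $\bar g_r=x_{i_{r-1}i_r}(a_r)$. The degree $n$ part of
$$(\overline\Theta(g_1)-1)\cdots(\overline\Theta(g_n)-1)$$
is $a_1\cdots a_nE_{i_0i_n}\ne0$. This is a contradiction. ∎

## 6. Construction of the fields

Let $F$ be a number field of class number prime to $p$, with absolute Galois group $G_F$. Put
$$u=\dim_{\mathbb F_p}\mathcal O_F^\times\otimes\mathbb F_p\ \ge\ \tfrac12[F:\mathbb Q]-1.$$
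Let $U_v$ be the unit group of $F_v$ if $v$ is finite, and let $U_v=F_v^\times$ if $v$ is infinite. We identify Galois characters with idele class characters by class field theory.

Call a prime $v$ *tame* if its norm $Nv$ is congruent to $1$ modulo $p$. Then $U_v\otimes\mathbb F_p$ has order $p$. The maximal pro-$p$ quotient $G_v$ of the local Galois group has generators $\tau_v,\sigma_v$, with $\tau_v$ generating inertia, and the single relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{Nv}$.

**Lemma 6.1.** *Let $W$ be the group of $S'$-units of $F$, for a finite set of primes $S'$, and let $\lambda:W\to\mathbb F_p$ be a homomorphism. There are infinitely many tame primes $v\notin S'$ for which $\lambda$ extends to a surjection $U_v\to\mathbb F_p$.*

*Proof.* Let $F'=F(\mu_p)$ and identify $\mu_p$ with $\mathbb F_p$. Since $[F':F]$ is prime to $p$, the group $W/W^p$ injects into $F'^\times/F'^{\times p}$. By Kummer theory, $\lambda$ is an element of $\mathrm{Gal}(F'(W^{1/p})/F')$. By Chebotarev's theorem it is the Frobenius element over $F$ of a prime above $v$, for infinitely many $v$. Such a $v$ splits in $F'$, and the corresponding $p$-th power residue symbol extends $\lambda$. ∎

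Apply the lemma to a basis of $\mathrm{Hom}(\mathcal O_F^\times,\mathbb F_p)$. We obtain a set $S_0$ of $u$ tame primes such that
$$\mathcal O_F^\times\otimes\mathbb F_p\ \xrightarrow{\ \sim\ }\ \prod_{v\in S_0}U_v\otimes\mathbb F_p.\tag{6.1}$$
The use of units to absorb ramification in this way is standard; compare [Oz].

**Lemma 6.2.**

1. *Restriction gives a bijection $\mathrm{Hom}(G_F,\mathbb F_p)\to\bigoplus_{v\notin S_0}\mathrm{Hom}(U_v,\mathbb F_p)$.*
2. *Let characters $\alpha_v:G_v\to\mathbb F_p$ be given for $v\in S_0$. For infinitely many tame primes $\mathfrak l\notin S_0$ there is a character $G_F\to\mathbb F_p$ which restricts to the $\alpha_v$, is ramified at $\mathfrak l$, and is unramified outside $S_0\cup\{\mathfrak l\}$.*

*Proof.* The group $(\prod_vU_v)/\mathcal O_F^\times$ is open of index prime to $p$ in the idele class group. So the two groups have the same characters with values in $\mathbb F_p$, and (1) follows from (6.1).

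For (2), let $W$ be the group of $S_0$-units. Apply Lemma 6.1 to $\lambda=-\sum_{v\in S_0}\alpha_v|_W$, obtaining a prime $\mathfrak l$ and a surjection $\psi:U_{\mathfrak l}\to\mathbb F_p$. Then $\psi+\sum\alpha_v$ is a character of
$$\Big(\prod_{v\in S_0}F_v^\times\times\prod_{v\notin S_0}U_v\Big)\Big/W.$$
This group is also open of index prime to $p$ in the idele class group, so the character extends. ∎

Choose $n_0$ such that $\frac12n_0-1\ge10(75sd_0+1)^2$, and assume that $[F:\mathbb Q]\ge n_0$. Let $d$ be the largest integer for which $10D^2\le u$. Then $d\ge d_0$ and
$$|\mathcal P|\le u<10(D+75s)^2\le40D^2.\tag{6.2}$$

Fix a surjection $S_0\to\mathcal P$. For $v\in S_0$ let $\alpha_v:G_v\to V$ be the homomorphism sending $(\tau_v,\sigma_v)$ to the pair assigned to $v$. Let $b_1,\dots,b_D$ be the basis of $V$ consisting of $z$ and the vectors $z+x_{ij}(a)$.

Apply Lemma 6.2(2) to the $b_r$-coordinates of the $\alpha_v$, for each $r$. We obtain characters $\chi_1,\dots,\chi_D$, and we may take the corresponding primes $\mathfrak l_1,\dots,\mathfrak l_D$ to be distinct. Put $S=S_0\cup\{\mathfrak l_1,\dots,\mathfrak l_D\}$. Let $G_S$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified at all places outside $S$, and put
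$$\chi=\sum_r\chi_rb_r:G_S\to V.$$

The element $\chi(\tau_{\mathfrak l_r})$ is a non-zero multiple of $b_r$, so $\chi$ is surjective. By Lemma 6.2(1) we have $\dim\mathrm{Hom}(G_S,\mathbb F_p)=D$. Hence $\chi$ identifies $G_S/\Phi(G_S)$ with $V$. Choose a surjection $\mathcal F\to G_S$ compatible with this identification. For $v\in S$, lift the images of $\tau_v,\sigma_v$ to $\mathcal F$, keeping the same names.

The next lemma is a special case of Koch's presentation theorem [Ko, Chapter 11].

**Lemma 6.3.** *The kernel $\mathcal N$ of $\mathcal F\to G_S$ is normally generated by the elements $\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-Nv}$, $v\in S$.*

*Proof.* Suppose not. Then these elements lie in a normal subgroup $\mathcal N'$ of $\mathcal F$ which has index $p$ in $\mathcal N$. The group $\mathcal E=\mathcal F/\mathcal N'$ is a central extension of $G_S$ by $\mathbb F_p$. It is non-split, because $\mathcal N\subset\Phi(\mathcal F)$.

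The map $G_F\to G_S$ lifts to $\mathcal E$ on each decomposition group. For $v\in S$ this holds by the choice of $\mathcal N'$, and for $v\notin S$ there is an unramified lift. The map $H^2(F,\mathbb F_p)\to\prod_vH^2(F_v,\mathbb F_p)$ is injective, by restriction to $F(\mu_p)$ and the Hasse principle for the Brauer group. So there is a global lift $\varphi:G_F\to\mathcal E$.

At each $v\notin S$, the map $\varphi$ differs from an unramified lift by a local character. Almost all of these characters are unramified, since the kernel $\mathbb F_p$ injects into a finite quotient of $\mathcal E$. By Lemma 6.2(1) we can twist $\varphi$ by a global character so that it becomes unramified outside $S$. It then factors through $G_S$ and splits $\mathcal E$, a contradiction. ∎

Let $\zeta:V\to\mathbb F_p$ be the linear form with $\zeta(z)=1$ and $\zeta(x_{ij}(a))=0$. Let $K/F$ be the cyclic extension of degree $p$ cut out by $\zeta\circ\chi$.

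**Theorem 6.4.** *The group $G=\mathrm{Gal}(K^{\mathrm{ur}}/F)$ is an infinite $\mathcal P$-group. Consequently $K$ satisfies the conclusions of Theorems 1.1 and 1.3. Infinitely many fields $K$ arise in this way.*

*Proof.* The form $\zeta$ takes the value $1$ on each $b_r$ and on the first entry of each pair in $\mathcal P$. So $K/F$ is ramified exactly at the primes of $S$. Varying $\mathfrak l_1$ therefore gives infinitely many fields.

The extension $K^{\mathrm{ur}}/F$ is Galois and unramified outside $S$, and its inertia groups at $S$ have order $p$. Thus $G$ is a quotient of the group $G'$ obtained from $G_S$ by imposing $\tau_v^p=1$ for all $v\in S$. Conversely, the inertia groups in $G'$ inject into $\mathrm{Gal}(K/F)$, so the field cut out by $G'$ is unramified over $K$. Hence $G=G'$.

Since $Nv\equiv1\pmod p$, Lemma 6.3 now gives
$$G=\mathcal F\big/\big\langle\!\big\langle\,\tau_v^p,\ [\tau_v,\sigma_v]\ :\ v\in S\,\big\rangle\!\big\rangle.$$
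The pairs indexed by $S_0$ reduce to elements of $\mathcal P$, and every element of $\mathcal P$ occurs. The elements $\tau_{\mathfrak l_r}$ generate $G$ and have order $p$, so $G^{\mathrm{ab}}$ is finite. Thus $G$ is a $\mathcal P$-group. By (6.2) we have $|S|=u+D\le50D^2$, so $G$ is infinite by Proposition 5.1.

The group $\Gamma_K$ has index $p$ in $G$, so it is infinite. A representation of $\Gamma_K$ over a coefficient ring induces to a representation of $G$, which has finite image by Theorem 4.4. Hence the original representation has finite image. This proves Theorem 1.1, and Theorem 1.3 follows from Theorem 4.2. ∎

## Appendix A. A nil rewriting system

We prove Theorem 2.1 by building a rewriting system which simulates itself on blocks of length $m$. A non-null word then yields a longer one, while a periodic non-null word would yield one of smaller period. Self-simulation of this kind goes back to Gács [Ga], and was used to construct aperiodic tilings by Durand, Romashchenko and Shen [DRS]. The notation of this appendix is independent of the main text.

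### A.1. Formulas and circuits

Let $Q$ be a field of odd prime order, to be chosen later. We fix eleven symbols for functions $Q\to Q$. Five of them denote the functions sending $a$ to $a$, $1$, $a/2$, $a^2$ and $a^{-1}$, where $0^{-1}=0$. The other six are called *tables*, and their meaning will also be chosen later.

A *formula* is an expression built from variables and $0$ using $+$, $-$ and these symbols. Products are given by the formula $ab=((a+b)^2-a^2-b^2)/2$, and the indicator of $a=0$ is $1-aa^{-1}$. So formulas can express definitions by finitely many cases, when the cases are Boolean combinations of equalities between formulas.

A *gate* is one of the following $24$ expressions for permutations of $Q^2$: the identity, the swap, and $(a,b)\mapsto(a,b\pm\phi(a))$ for a function symbol $\phi$. The inverse of a gate is a gate. A *circuit of width $2m$* is a finite sequence of gates, each applied to two neighbouring coordinates of $Q^{2m}$. We number the coordinates from $0$.

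**Lemma A.1.** *Let $c:Q^4\to Q^{10}$ and $c':Q^{10}\to Q^4$ be given by formulas. There are an odd integer $m\ge5$ and a circuit of width $2m$, depending only on the formulas, with the following property. For any choice of $Q$ and of the tables such that $c'\circ c=\mathrm{id}$, the circuit sends the vector with $u\in Q^4$ in positions $0,1,m,m+1$ and zeros elsewhere to $(c(u),0,\dots,0)$.*

*Proof.* This is Bennett's argument [Be]. Using swaps, any gate can be applied to any two coordinates. Evaluate the subformulas of $c$ one at a time in unused coordinates, add the results to ten further coordinates, and undo the evaluation. This produces $(u,c(u),0,\dots,0)$, up to the order of the coordinates. In the same way subtract $c'(c(u))$ from the four coordinates holding $u$. Finally, permute the coordinates. Any sufficiently large odd $m$ provides enough room. ∎

### A.2. The system attached to a circuit

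Let any circuit of width $2m$ be given, with $m\ge5$ odd. By inserting identities we can arrange it in an even number $h\ge2m$ of layers of the following form. For $0\le t<h$, layer $t$ applies a gate $g_{x,t}$ to the coordinates $(x,x+1)$, for each $x\in\mathbb Z/2m$ with $x+t$ even. The gates $g_{-1,t}$ are identities. For negative layers we put
$$g_{x+m,\,-1-t}=g_{x,t}^{-1}\qquad(0\le t<h).$$
Since $m$ is odd, $g_{x,t}$ is now defined whenever $-h\le t<h$ and $x+t$ is even.

A *place* is an element of $\Pi=\mathbb Z/2m\times\{-h,\dots,h\}$. The place $(x+1,t')$ *follows* $(x,t)$ if $t'=t$, or if $\{t,t'\}=\{r,r+1\}$ with $x+r$ odd. Thus at most two places follow a given one. The *test places* are $(1,h)$, $(m+1,-h)$, and the places $(x,0)$ with $x\not\equiv0,1\pmod m$.

Choose $Q$ with $|Q|>|\Pi|$, and identify $\Pi$ with a subset of $Q$. Let $\Sigma=Q^2$. We call the second coordinate of a letter its *value*. A word $u=(\pi,a)(\pi',b)$ lies *outside* $Z$ if and only if:

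- $\pi$ and $\pi'$ are places and $\pi'$ follows $\pi$;
- each letter of $u$ at a test place has value $0$.

We now define $f(u)$ and an element $\epsilon(u)\in Q$. If $\pi=(x,t)$ and $\pi'=(x+1,t)$ are places with the same $t$, we use the following rules.

- **(M1)** If $x+t$ is even and $t<h$, replace $t$ by $t+1$ in both places and apply $g_{x,t}$ to $(a,b)$. Put $\epsilon(u)=1$.
- **(M2)** If $x+t$ is odd and $t>-h$, replace $t$ by $t-1$ in both places and apply $g_{x,t-1}^{-1}$ to $(a,b)$. Put $\epsilon(u)=-1$.
- **(M3)** If $\pi=(0,h)$ or $\pi=(m,-h)$, replace $a$ by $-a$. Put $\epsilon(u)=a$.

In all other cases put $f(u)=u$ and $\epsilon(u)=0$. The three rules are mutually exclusive, and $f$ is an involution. We have $\epsilon(f(u))=-\epsilon(u)$, and $\epsilon(u)=0$ implies $f(u)=u$.

Put $\nu(u)=1$ if $u\in Z$ or $f(u)\in Z$, and $\nu(u)=0$ otherwise. Regarding $u$ as a vector in $Q^4$, define
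$$c(u)=\big(\epsilon(u),\ \nu(u),\ u+f(u),\ \epsilon(u)(u-f(u))\big)\in Q^{10},$$
and $c'(e,n,y,y')=(y+e^{-1}y')/2$. Then $c'\circ c=\mathrm{id}$. Moreover, $c(f(u))$ is obtained from $c(u)$ by changing the sign of the first entry.

We let the six tables be the following functions of $\pi=(x,t)\in\Pi$, extended by zero to $Q$:

1. the constant $1$;
2. the indicator of the test places;
3. the place $(x+1,t)$;
4. the other place following $\pi$, or $(x+1,t)$ if there is none;
5. a number from $1$ to $50$ recording which rule, if any, applies at $\pi$, and with which gate;
6. the place which replaces $\pi$ under that rule, or $\pi$ if no rule applies.

The definitions of $Z$, $f$ and $\epsilon$ are definitions by a fixed finite list of cases. They refer to the circuit, to $m$ and to $h$ only through these tables. Hence **$c$ and $c'$ are given by formulas which do not depend on the circuit.**

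We can therefore make our choices in the following order. Write down these formulas. Take the circuit supplied by Lemma A.1 and arrange it in layers. Then choose $Q$ and define the tables as above. There is no circularity, because the tables depend only on which of the $24$ expressions stands at each position of the circuit. We show that the resulting system $(\Sigma,f,Z)$ satisfies Theorem 2.1.

### A.3. Runs and cuts

A *run* is a function $\alpha:\mathbb Z\times\{-h,\dots,h\}\to Q$ such that
$$(\alpha(x,t+1),\alpha(x+1,t+1))=g_{x,t}(\alpha(x,t),\alpha(x+1,t))$$
whenever $g_{x,t}$ is defined. A run is determined by any one of its rows $\alpha(\cdot,t)$.

A *cut* is a function $t:\mathbb Z\to\{-h,\dots,h\}$ such that $(x+1,t(x+1))$ follows $(x,t(x))$ for all $x$. We write $[\alpha,t]$ for the bi-infinite word whose $x$-th letter has place $(x,t(x))$ and value $\alpha(x,t(x))$. A *round* is a simultaneous application of moves (M1) or (M2) to disjoint pairs of positions.

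**Lemma A.2.** *Let $t$ be a cut and let $-h\le r\le h$.*

1. *A move (M1) or (M2), or a round, turns $[\alpha,t]$ into $[\alpha,t']$ for a cut $t'$.*
2. *Finitely many rounds turn any word whose places form the cut $t$ into a word whose places form the constant cut $r$. The positions of the moves depend only on $t$ and $r$. They avoid every $x$ with $t(x)=r$, and the rounds preserve every period of the word.*

*Proof.* Let $x+q$ be even. Changing $t(x)$ between $q$ and $q+1$ does not affect the condition relating positions $x-1$ and $x$, because $x-1+q$ is odd. The same holds for $t(x+1)$ and the condition relating $x+1$ and $x+2$. This proves (1).

For (2), suppose that $q=\min t<r$ and that $t(x)=q$. Put $x'=x+1$ if $x+q$ is even, and $x'=x-1$ otherwise. The cut condition gives $t(x')\in\{q,q-1\}$, so $t(x')=q$. Thus the positions where $t$ is minimal form disjoint pairs, and one round of moves (M1) raises them all. Similarly, if $\max t>r$, one round of moves (M2) lowers all the maxima. Repeat until $t$ is constant. ∎

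For a bi-infinite word $w=(w_j)_{j\in\mathbb Z}$, let $\alpha_w$ be the run whose row $0$ has the letter $w_j\in Q^2$ in positions $mj,mj+1$, and zeros elsewhere. Call the interval $[mj,mj+2m)$ *zone $j$*, and put $h_j=(-1)^jh$.

Going up from row $0$ applies the circuit separately to each even zone. Going down applies it separately to each odd zone. By Lemma A.1, row $h_j$ of $\alpha_w$ therefore equals $(c(w_jw_{j+1}),0,\dots,0)$ on zone $j$. This has two consequences.

- **(a)** The value of $\alpha_w$ at $(mj+1,h_j)$, which is a test place, is $\nu(w_jw_{j+1})$.
- **(b)** If $w'$ is obtained from $w$ by the move at positions $j,j+1$, then row $h_j$ of $\alpha_{w'}$ is obtained from row $h_j$ of $\alpha_w$ by changing the sign at position $mj$. This is a move (M3).

**Proposition A.3.** *Every non-empty word has a null power.*

*Proof.* Call a bi-infinite word null if it has a null finite factor. Moves and rounds do not change this property, since a finite factor can be enlarged so as not to split a moved pair. It suffices to show that every periodic bi-infinite word is null.

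Suppose not, and let $W$ be a non-null periodic word whose period $n$ is as small as possible. It has no factor in $Z$. So after a shift its places form a cut, and $2m$ divides $n$. By Lemma A.2 we may assume that this cut is constant equal to $0$. The values at the test places vanish, so $W=[\alpha_w,0]$ for a word $w$ of period $n/m$. By the minimality of $n$, the word $w$ is null.

If $w'$ is obtained from $w$ by a move, then Lemma A.2 and (b) connect $[\alpha_w,0]$ to $[\alpha_{w'},0]$ by finitely many rounds and one move. We may therefore assume that $w_jw_{j+1}\in Z$ for some $j$. Then $[\alpha_w,h_j]$ has a factor in $Z$ by (a). Hence $W$ is null by Lemma A.2, a contradiction. ∎

**Proposition A.4.** *There are non-null words of every length.*

*Proof.* Single letters are non-null, and so are factors of non-null words. It therefore suffices to construct a non-null word of length $mL$ from a non-null word $v$ of length $L$.

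Place each word $v'$ equivalent to $v$ in positions $0,\dots,L-1$, and extend it by the letter $(0,0)$ on both sides. Let $\mathcal W$ be the set of restrictions to $[0,mL)$ of the words $[\alpha_{v'},t]$, where $v'$ is equivalent to $v$ and $t$ is a cut vanishing outside $[0,mL)$. This set is non-empty. We show that its words have no factor in $Z$ and that it is closed under moves. All its words are then non-null.

A cut changes by at most $1$ at each step. So if $t(x)=\pm h$, then $h-1\le x\le mL-h$. Since $h\ge2m$, every zone $j$ containing such an $x$ lies in $[0,mL)$. Hence $v'_jv'_{j+1}$ is a factor of the non-null word $v'$. By (a), the values at test places in rows $\pm h$ vanish. Those in row $0$ vanish by definition. Thus no word of $\mathcal W$ has a factor in $Z$.

By Lemma A.2(1), $\mathcal W$ is closed under (M1) and (M2). Consider a move (M3). It changes a sign at a position $x=mj$ with $t(x)=h_j$. As above, $v'_jv'_{j+1}$ is a factor of $v'$. Let $v''$ be the result of applying $f$ to this factor.

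By (b), the words $[\alpha_{v'},h_j]$ and $[\alpha_{v''},h_j]$ differ only by the sign at $x$. By Lemma A.2(2), they are carried to $[\alpha_{v'},t]$ and $[\alpha_{v''},t]$ by the same rounds, none of which involves $x$. So these last two words also differ only by the sign at $x$. The result of the move is therefore the restriction of $[\alpha_{v''},t]$, which lies in $\mathcal W$. ∎
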